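\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\eps{\varepsilon}\def\al{\alpha}\def\vp{\varphi}
\def\cP{\mathcal P}\def\cV{\mathcal V}\def\cD{\mathcal D}
\DeclareMathOperator{\dist}{dist}

\title{Minimal self-joinings and mixing for toral translations\\ induced on curved domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The map that a circle rotation induces on an interval is never mixing, and it is typically rigid. We show that curved domains in higher dimension behave in the opposite way.

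A translation of $\T^2$ of Roth type induces on every smooth strictly convex set $\Omega$ a mixing map with minimal self-joinings of all orders. In any dimension $d\ge2$, almost every translation induces on a given real-analytic domain $\Omega$ a map that is mixing of all orders. The same holds for the special flows under $a+\chi_\Omega$, for all $a>0$ outside an explicit countable set. This answers a question of Dolgopyat and Fayad in the strictly convex case.

The proofs rest on a Ratner-type drift between nearby orbits, observed only where the encounters with the boundary are isolated.
\end{abstract}

\section{Introduction}

Every ergodic automorphism of a non-atomic probability space induces a mixing map on some measurable set \cite{FO}. It is much less clear whether a translation can do so on an ordinary geometric set. On the circle it cannot. Interval exchanges, and special flows over rotations under functions of bounded variation, are never mixing \cite{Ka,Ko}, and typical interval exchanges are rigid \cite{Ve}. Over $\T^2$, mixing special flows were constructed by Fayad under analytic functions \cite{Fa}, and by Fr\c{a}czek and Lema\'nczyk under piecewise smooth functions with non-zero mean slopes \cite{FL}. Both constructions use specially chosen frequencies, and both draw their shear from the derivative of the ceiling function.

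A step function has no derivative to draw on. In the section of their survey \cite{DF2} devoted to special flows, Dolgopyat and Fayad ask whether the flow over a translation of $\T^d$, $d\ge2$, under $a+\chi_\Omega$ is nevertheless mixing for typical parameters. They ask this for polyhedra and for strictly convex analytic sets. For the latter, they proved that the Birkhoff sums of $\chi_\Omega$ at time $N$ fluctuate at the scale $N^{(d-1)/2d}$ when the parameters are random \cite{DF1}. Mixing, however, depends on the distribution of these sums at unit scale, for a fixed translation and for all large $N$. The corresponding induced maps are piecewise translations, of the kind studied by Alevy, Kenyon and Yi under the name of domain exchange maps. Those authors proved that the orbits are dense and equidistributed \cite{AKY}. Ergodicity of related cocycles over $\T^2$ is studied in \cite{CC}. We know of no earlier result on mixing or on self-joinings when the boundary is curved. Informally, we prove the following.

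\medskip
\noindent{\bf Theorem.} {\it For a strictly convex or real-analytic domain and almost every translation of $\T^d$, $d\ge 2$, the induced map and the typical special flow under $a+\chi_\Omega$ are mixing of all orders. For strictly convex domains in $\T^2$ they have minimal self-joinings.}
\medskip

Our method goes back to Ratner \cite{Ra}. If two nearby orbits drift apart by a bounded non-zero shift along the flow, and keep this shift for a definite fraction of the elapsed time, then joinings acquire an additional invariance. The same mechanism gives minimal self-joinings for Chacon's map \cite{dJRS}, and it upgrades mixing to multiple mixing \cite{RT}. It was applied to step functions over circle rotations of bounded type in \cite{FLL}. Fayad and Kanigowski \cite{FK} made it work for mixing surface flows, where a badly timed encounter with a singularity destroys the drift. Their idea is that one may choose where to look: a single window free of such encounters is enough, and they find it in the past or in the future, according to the pair of points. Minimal self-joinings for typical Arnol'd flows were later obtained by Zhai \cite{Zh}.

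Here the singular set is the hypersurface $\partial\Omega$. Each time it passes between two nearby orbits, their relative shift changes by $\pm1$. The badly timed encounters are those that come in clusters, and we cannot exclude clusters in both directions of time. We therefore choose a {\em scale}, where \cite{FK} chooses a direction. Curvature makes clusters unlikely at each scale, and an entropy count finds a scale at which a given joining contains usable pairs. Isolated encounters also give mixing itself, through a contraction repeated over many scales.

\medskip
We now state the results precisely. Let $d\ge2$. A {\em domain} is a non-empty compact set $\Omega\subset\R^d$, equal to the closure of its interior, with $C^\infty$ boundary, that projects injectively to $\T^d$. It is {\em strictly convex} if it is convex and $\partial\Omega$ has positive Gaussian curvature. It is {\em of finite type} if no hyperplane has contact of infinite order with $\partial\Omega$. Every domain with real-analytic boundary is of finite type.

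We always assume that $1,\al_1,\dots,\al_d$ are rationally independent, and we denote their rational span by $\Q_\al$. Let $R x=x+\al$ and let $R_\Omega$ be the first return map of $R$ to $\Omega$. We write $\|\cdot\|$ for the distance to the integer lattice, and we put
\[
\cD=\{\al:\ \text{there are }\theta<1,\ c>0\text{ with }\|n\al\|\ge cn^{-\theta}\text{ for all }n\ge1\}.
\]
The vector $\al$ is {\em of Roth type} if $\|k\cdot\al\|\ge c_\eps|k|^{-d-\eps}$ for all $\eps>0$ and $k\in\Z^d\setminus\{0\}$. By Khintchine's transference principle \cite[Ch.~V]{Ca}, it then satisfies $\|n\al\|\ge c'_\eps n^{-1/d-\eps}$, so it lies in $\cD$. Almost every $\al$ is of Roth type, and so is every algebraic $\al$ \cite{Sc}.

\subsection{Mixing of all orders}

\begin{theorem}\label{mix}
Assume either that $\Omega$ is strictly convex and $\al\in\cD$, or that $\Omega$ is of finite type and $\al$ belongs to a set of full measure depending on $\Omega$. Then $R_\Omega$ is mixing of all orders, and so is the special flow over $R$ under $a+\chi_\Omega$ for every positive $a\notin\Q_\al$.
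\end{theorem}

The condition on $a$ is necessary. Write $e(t)=e^{2\pi it}$. If $la\in k\cdot\al+\Z$ for an integer $l\ne0$ and some $k\in\Z^d$, then $e(ls+k\cdot x)$ is an eigenfunction of the flow. A recent preprint \cite{OA} announces that every mixing transformation is mixing of all orders. We do not use it: we prove the stronger fact that pairwise independent self-joinings of our systems are products.

\subsection{Minimal self-joinings}

A map or flow $(T_t)$ has {\em minimal self-joinings} if, for every $k$, each of its ergodic $k$-fold self-joinings is a product of off-diagonal measures. These are the images of the invariant measure under the maps $\xi\mapsto(T_{t_1}\xi,\dots,T_{t_l}\xi)$.

\begin{theorem}\label{msj}
Let $d=2$, let $\Omega$ be strictly convex and let $\al$ be of Roth type. Then $R_\Omega$ has minimal self-joinings, and so does the special flow over $R$ under $a+\chi_\Omega$ for every positive $a\notin\Q_\al$.
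\end{theorem}

A weakly mixing map with minimal self-joinings has no non-trivial factor and commutes only with its powers \cite{dJR}. This gives completely explicit examples.

\begin{corollary}
The first return map of $(x,y)\mapsto(x+\sqrt2,y+\sqrt3)$ to any disc of radius less than $1/2$ in $\T^2$ is mixing of all orders, has no non-trivial factor, and commutes only with its powers.
\end{corollary}

We do not treat polyhedra, and we do not know whether Theorem \ref{msj} holds for $d\ge3$.

\subsection{Plan of the paper}

Section \ref{s.drift} derives the additional invariance of joinings from isolated encounters. In Section \ref{s.crit} we give a criterion for mixing of all orders in terms of the visits to $\partial\Omega$. Section \ref{s.convex} verifies it for strictly convex domains, and Section \ref{s.msj} proves Theorem \ref{msj}. Appendix \ref{app} verifies the criterion for domains of finite type and almost every $\al$.

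\section{Isolated encounters and joinings}\label{s.drift}

Let $\vp=\chi_\Omega$, $f=a+\vp$ and $\bar f=\int f$. We allow $a=0$. Birkhoff sums over $R$ are denoted by $f^{(n)}$, $n\in\Z$. The space $X=\{(x,s):0\le s<f(x)\}$ carries the normalized Lebesgue measure $\mu$. For $(x,s)\in\T^d\times\R$ put
\[
\pi(x,s)=(x+n\al,\,s-f^{(n)}(x))\in X,\qquad\text{where } f^{(n)}(x)\le s<f^{(n+1)}(x).
\]
The special flow is $T_t(x,s)=\pi(x,s+t)$. For $a=0$ it is the suspension of $R_\Omega$, and $T_1(x,s)=(R_\Omega x,s)$.

The constants $c,C>0$ may depend on $\Omega,\al,a$ and on the order of the joining considered. Since $f$ is Riemann integrable,
\begin{equation}\label{ue}
f^{(n)}(x)=n\bar f+o(|n|)\quad\text{uniformly in }x.
\end{equation}
Let $U_r=\{x\in\T^d:\dist(x,\partial\Omega)\le r\}$. Then $|U_r|\le Cr$, and $\vp(x+v)\ne\vp(x)$ implies $x\in U_{|v|}$. Hence
\begin{equation}\label{shadow}
\pi(x+v,s)=\pi(x,s)+(v,0)\quad\text{if } x+n\al\notin U_{|v|}\text{ for all }|n|\le C(1+|s|).
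\end{equation}
A {\em scale} is a number $r=2^{-j}$, and limits as $r\to0$ are taken along scales.

\begin{definition}
Fix $0<b,\kappa\le1$ and $K\ge4$. A tuple $(x_1,\dots,x_k)\in(\T^d)^k$ is {\em clean at scale $r$} if the following hold.
\begin{itemize}
\item[(C1)] If $(i,n)\ne(i',n')$, $0\le n,n'\le2K/r$, and both $x_i+n\al$ and $x_{i'}+n'\al$ lie in $U_r$, then $|n-n'|>\kappa/r$.
\item[(C2)] For every $i$ and every $v$ with $br\le|v|\le r$, there is $0\le n\le K/r$ with $\vp(x_i+v+n\al)\ne\vp(x_i+n\al)$.
\end{itemize}
A point $((x_i,s_i))_{i\le k}$ of $X^k$ is clean if $(x_i)_{i\le k}$ is.
\end{definition}

Given $\eps>0$, let $\cP_j$ be the partition of $X^k$ obtained by cutting $(\T^d)^k$ into dyadic cubes of side $2^{-j}$ and each height coordinate into intervals of length $\eps$. Entropies and logarithms are in base $2$. We let $T_t$ act diagonally on $X^k$, and we write $T^{[i]}_t$ for its action on the $i$-th coordinate alone.

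\begin{proposition}\label{crit}
Let $\rho$ be an ergodic $k$-fold self-joining of $(T_t)$. Let $\lambda>0$, $\ell=\lceil4kd/\lambda\rceil$ and $b=2^{-\ell-d}$. Assume that there are $K,\kappa$ with the following property. For every $Y\subset X^k$ with $\rho(Y)\ge1/2$ and every $\eps>0$, one can find arbitrarily large integers $j_1<j_2$, congruent modulo $\ell$, and a probability measure $\nu$ on $Y$ such that
\begin{itemize}
\item[(a)] $H_\nu(\cP_{j_2})-H_\nu(\cP_{j_1})\ge\lambda(j_2-j_1)$;
\item[(b)] for $j_1\le j\le j_2$, the points that are not clean at scale $2^{d-j}$ have $\nu$-measure less than $\lambda/(2kd)$.
\end{itemize}
Then $\rho$ is invariant under $T_1^{[i]}$ for some $i$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\eps_0>0$ and a finite family of Lipschitz functions $\Phi$ on $(\T^d\times\R)^k$ such that, for each $i$ and $p=\pm1$, one of them satisfies
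\begin{equation}\label{sep}
\Big|\int\Phi\circ T_p^{[i]}\,d\rho-\int\Phi\,d\rho\Big|>\eps_0 .
\end{equation}
Choose $Y$ with $\rho(Y)\ge1/2$ on which the ergodic averages of all the functions $\Phi$ and $\Phi\circ T_{\pm1}^{[i]}$ converge uniformly. Take $\eps$ small, and then $j_1$ large.

{\em Choice of the scale.} Call an atom of $\cP_j$ {\em wide} if every point of $Y$ in it differs from some other point of $Y$ in it by at least $2^{-j-\ell}$ in some base coordinate. An atom of $\cP_j$ contains at most $2^{kd\ell}$ atoms of $\cP_{j+\ell}$. If it is not wide, at most $3^{kd}$ of them meet $Y$. Therefore
\[
H_\nu(\cP_{j+\ell})-H_\nu(\cP_j)\le2kd+kd\ell\,\nu(\text{wide atoms of }\cP_j).
\]
By (a), the left side is at least $\lambda\ell$ for some $j\in[j_1,j_2)$. For this $j$ the wide atoms have measure at least $\lambda/(2kd)$. Put $r=2^{d-j}$. By (b), there are points $\xi=((x_l,s_l))$ and $\xi'=((x_l+v_l,s_l'))$ of $Y$ such that $\xi$ is clean at scale $r$, $|s_l-s'_l|\le\eps$ for all $l$, and $br\le\max_l|v_l|\le r$.

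{\em The drift.} Let $n_0\ge0$ be the first time at which $\vp(x_i+v_i+n_0\al)\ne\vp(x_i+n_0\al)$ for some $i$. By (C2), $n_0\le K/r$. By (C1), this is the only such event, in any coordinate, up to time $n_0+\kappa/r$. Thus
\[
f^{(n)}(x_l+v_l)-f^{(n)}(x_l)=p_l\qquad(n_0<n\le n_0+\kappa/r),
\]
where $p_i=\pm1$ and $p_l=0$ for $l\ne i$. Let $I=\bar f\cdot[n_0+\frac{\kappa}{3r},\,n_0+\frac{2\kappa}{3r}]$. By \eqref{ue}, for $t\in I$ and every $l$,
\[
\pi(x_l+v_l,s_l'+t)=\pi(x_l,s_l'+t-p_l)+(v_l,0).
\]
Replacing $s'_l$ by $s_l$ on the right moves the point by at most $\eps$, unless it is within time $\eps$ of the base. This exception concerns a proportion $O(\eps)$ of $I$. Hence
\[
\frac1{|I|}\int_I\Phi(T_t\xi')\,dt=\frac1{|I|}\int_I\Phi\circ T^{[i]}_{-p_i}(T_t\xi)\,dt+O(\eps+r).
\]
We have $|I|\ge\frac{\kappa}{6K}\max I$, and $|I|\to\infty$ as $j_1\to\infty$. By the choice of $Y$, the two averages approach the two integrals in \eqref{sep}. This is a contradiction when $\eps$ is small.
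\end{proof}

If $T_1$ is ergodic, the conclusion implies that the $i$-th coordinate is independent of the others, by the mean ergodic theorem. For $a=0$ we apply the proposition to the suspension of an ergodic self-joining $\rho_0$ of $R_\Omega$, that is, to the measure with base distribution $\rho_0$ and one common uniform height. Since $R_\Omega$ is ergodic, the $i$-th coordinate of $\rho_0$ is again independent of the others. We use this convention to treat maps and flows together.

\section{A criterion for mixing of all orders}\label{s.crit}

Let $\omega$ be the surface measure of $\partial\Omega$. Given smooth functions $\psi\ge0$ on $\partial\Omega$ and $w\ge0$ on $\R^d$, with $w$ compactly supported, let $u_r$ be the periodization of
\begin{equation}\label{ur}
x\mapsto r^{1-d}\int w\Big(\frac{x-\zeta}{r}\Big)\psi(\zeta)\,d\omega(\zeta).
\end{equation}
These functions are bounded uniformly in $r$, and
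\begin{equation}\label{urhat}
\widehat{u_r}(k)=r\,\widehat{\psi\omega}(k)\,\widehat w(rk),\qquad\int u_r=c_ur .
\end{equation}

\begin{lemma}\label{mark}
Let $0<b\le1$. There are finitely many families $(u_r)$ as above, with $0\le u_r\le1$ and $c_u>0$, that have the following property for small $r$. If $br\le|v|\le r$, then for one of the families we have $\vp(x+v)\ne\vp(x)$ at every $x$ within distance $br/20$ of the support of $u_r$.
\end{lemma}

\begin{proof}
Cover $\{b\le|v|\le1\}$ by finitely many balls of radius $b/20$ centred in this set. For a centre $v_0$, take $\psi\ne0$ supported where the outer unit normal $\mathbf n$ satisfies $\mathbf n\cdot v_0\ge b/2$. This holds near a maximum of $x\cdot v_0$ on $\Omega$. Take $w\ne0$ small and supported within $b/20$ of $-v_0/2$. If $|v/r-v_0|\le b/20$ and $x$ is as stated, there is $\zeta\in\partial\Omega$ with $|x-\zeta|\le r$ and
\[
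\mathbf n(\zeta)\cdot(x-\zeta)\le-br/10,\qquad \mathbf n(\zeta)\cdot(x+v-\zeta)\ge br/10 .
\]
For small $r$ this gives $x\in\Omega$ and $x+v\notin\Omega$.
\end{proof}

We fix such families for $b=1,\frac12,\frac14,\dots$ and call them {\em markers}. Put $\gamma_r(z)=|U_r\cap(U_r+z)|$.

\begin{definition}
The pair $(\Omega,\al)$ has {\em uncorrelated visits} if the following hold.
\begin{itemize}
\item[(V1)] There is $C$ such that, for all $0\le A<B$,
\[
\limsup_{r\to0}\frac1r\sum_{A/r<m\le B/r}\gamma_r(m\al)\le C(B-A).
\]
\item[(V2)] For every marker there is $C_u$ such that, for all $K\in2^{\Z}$,
\[
\limsup_{r\to0}\big\|u_r^{(K/r)}-c_uK\big\|_2^2\le C_uK .
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{general}
Assume that $(\Omega,\al)$ has uncorrelated visits. Then $R_\Omega$, and the flow $(T_t)$ for positive $a\notin\Q_\al$, are mixing, and their pairwise independent self-joinings are product measures. In particular they are mixing of all orders.
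\end{theorem}

Theorem \ref{mix} follows from Theorem \ref{general} and the next two propositions, which are proved in Section \ref{s.convex} and Appendix \ref{app}.

\begin{proposition}\label{convex}
If $\Omega$ is strictly convex and $\al\in\cD$, then $(\Omega,\al)$ has uncorrelated visits.
\end{proposition}

\begin{proposition}\label{ae}
If $\Omega$ is of finite type, then $(\Omega,\al)$ has uncorrelated visits for almost every $\al$.
\end{proposition}

In the rest of this section we assume (V1) and (V2). The main step concerns the drift at time $N$,
\[
p_v(x)=\vp^{(N)}(x+v)-\vp^{(N)}(x)\in\Z .
\]

\begin{proposition}\label{spread}
For every $\eps>0$ there is $L$ with the following property. For all large $N$ there is a set $\cV$ of at most $L$ vectors, each of length at most $L/N$, such that
\[
\int_{\T^d}\Big|\frac1{\#\cV}\sum_{v\in\cV}e(\theta p_v(x))\Big|^2dx\le\eps\qquad\text{whenever }|1-e(\theta)|^2\ge\eps .
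\]
\end{proposition}

We first deduce mixing from it.

\subsection{Proof of mixing}

Let $F,G$ be real Lipschitz functions on $\T^d\times\R$, restricted to $X$. Define $\sigma_G$ by $\langle G\circ T_t,G\rangle=\int e(\theta t)\,d\sigma_G(\theta)$. Fix $\eps>0$ and large numbers $P,\tau$. Let $t\to+\infty$, put $N=\lfloor t/\bar f\rfloor$, and take $\cV$ from Proposition \ref{spread}. By invariance of $\mu$,
\begin{equation}\label{corr}
\langle G\circ T_t,F\rangle=\int_{\T^d}\frac{f(x)}{\bar f\tau}\int_0^\tau F(\pi(x,s))\,G(\pi(x,s+t))\,ds\,dx+O(1/\tau).
\end{equation}
Substitute $x+v$ for $x$, where $v\in\cV$. We have
\[
\pi(x+v,s+t)=\pi\big(x+N\al+v,\ s+t-f^{(N)}(x+v)\big),
\]
and the last argument is $o(N)$ by \eqref{ue}. Since $|U_{|v|}|=O(1/N)$, we may apply \eqref{shadow} outside a set of $x$ of measure $o(1)$. It gives, uniformly for $s\in[0,\tau]$,
\[
G(\pi(x+v,s+t))=G\big(\pi(x,s+t-p_v(x))\big)+o(1),
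\]
as well as $F(\pi(x+v,s))=F(\pi(x,s))+o(1)$ and $f(x+v)=f(x)$. Averaging \eqref{corr} over $\cV$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{cs}
|\langle G\circ T_t,F\rangle|^2\le C\|F\|_\infty^2\int_{\T^d}\frac1\tau\int_0^\tau\Big|\frac1{\#\cV}\sum_{v\in\cV}G\big(\pi(x,s+t-p_v(x))\big)\Big|^2ds\,dx+O(1/\tau)+o(1).
\end{equation}

For each integer $q$, the function $x\mapsto\int_0^{f(x)}G(x,s)G(\pi(x,s+q))\,ds$ is Riemann integrable. So the ergodic averages of $G\cdot G\circ T_q$ converge uniformly on $X$. Moreover $\|p_v\|_1\le N|U_{|v|}|\le CL$. Hence $\max_v|p_v(x)|\le P$ outside a set of measure $CL^2/P$. For such $x$, expanding the square shows that the average over $s$ in \eqref{cs} differs from
\[
\int\Big|\frac1{\#\cV}\sum_{v\in\cV}e(\theta p_v(x))\Big|^2d\sigma_G(\theta)
\]
by a quantity that tends to $0$ as $\tau\to\infty$, uniformly in $x$ and $t$. We apply Proposition \ref{spread} and let $t\to\infty$, $\tau\to\infty$, $P\to\infty$ and $\eps\to0$, in this order. The result is
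\[
\limsup_{t\to\infty}|\langle G\circ T_t,F\rangle|^2\le C\|F\|_\infty^2\,\sigma_G(\Z).
\]
Both sides are continuous in $G\in L^2(\mu)$. Hence $G\circ T_t\to0$ weakly whenever $\sigma_G(\Z)=0$.

If $a>0$, an eigenfunction with eigenvalue $l\in\Z$ has the form $e(ls)h(x)$ with $h\circ R=e(la)h$. For $a\notin\Q_\al$ this forces $l=0$ and $h$ constant, so the flow is mixing. If $a=0$, such an eigenfunction is $T_1$-invariant and depends only on $s$. Then $\sigma_G(\Z)=0$ for every function $G(x)$ of mean zero on $\Omega$, so $R_\Omega$ is mixing. \qed

\subsection{Proof of Proposition \ref{spread}}

We will choose a small $\kappa\in2^{\Z}$, then a large power $\Lambda$ of $4$, then an integer $J$. The constants below do not depend on these parameters, provided that $N$ is large in terms of them.

Let $2^j\le N<2^{j+1}$, and put $r_i=\Lambda^i2^{-j}$. Fix a unit vector $\mathbf e$. For $1\le i\le J$ define
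\[
\cV_0=\{0\},\qquad\cV_i=\cV_{i-1}\cup(\cV_{i-1}+r_i\mathbf e),\qquad A_0=1,\qquad A_i=2^{-i}\sum_{v\in\cV_i}e(\theta p_v).
\]
We will prove that $\|A_i\|_2$ is non-increasing in $i$ and that
\begin{equation}\label{contr}
\|A_i\|_2^2\le\|A_{i-1}\|_2^2-|1-e(\theta)|^2\big(c\kappa\|A_{i-1}\|_2^2-C\kappa^2\big)+C\Lambda^{-1/4}.
\end{equation}
This suffices. Indeed, choose $\kappa$ with $C\kappa\le c\eps/2$, and $\Lambda$ with $C\Lambda^{-1/4}\le c\kappa\eps^2/4$. If $|1-e(\theta)|^2\ge\eps$, then $\|A_i\|_2^2$ drops by at least $c\kappa\eps^2/4$ at each step until it is below $\eps$. So we can take $\cV=\cV_J$ with $J>4/(c\kappa\eps^2)$.

Fix $i$, and write $r=r_i$, $A=A_{i-1}$, $g=p_{r\mathbf e}$, $n=\kappa/r$ and $n'=\Lambda^{1/2}/r$. For $q\ge0$ we will use the identity
\begin{equation}\label{ends}
p_v\circ R^q-p_v=\sum_{m=N}^{N+q-1}\Delta_v\circ R^m-\sum_{m=0}^{q-1}\Delta_v\circ R^m,\qquad\Delta_v=\vp(\cdot+v)-\vp .
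\end{equation}

{\em Step 1: $A$ varies slowly along orbits.} The vectors of $\cV_{i-1}$ have length at most $2r/\Lambda$. By \eqref{ends}, $A\circ R^q=A$ outside a set of measure $2q|U_{2r/\Lambda}|$. Since $|A|\le1$,
\begin{equation}\label{slow}
\|A\circ R^q-A\|_2\le C\Lambda^{-1/4}\qquad(0\le q\le n').
\end{equation}

{\em Step 2: $g$ often jumps by one.} Let $E=\{|g\circ R^n-g|=1\}$. We claim that
\begin{equation}\label{E}
\int_E|A|^2\ge c\kappa\|A\|_2^2-C\kappa^2-C\Lambda^{-1/4}.
\end{equation}
Let $u=u_r$ be the marker given by Lemma \ref{mark} for $b=1$ and $v=r\mathbf e$. Let $Z(x)$ be the number of $m\in[0,n)\cup[N,N+n)$ with $x+m\al\in U_r$. If $Z(x)=1$ and $u^{(n)}(x)>0$, then $x\in E$ by \eqref{ends}. As $u^{(n)}\le Z$, it follows that
\[
\chi_E\ge u^{(n)}-Z(Z-1).
\]
The number $Nr$ stays in $[\Lambda^i,2\Lambda^i]$. Applying (V1) to finitely many intervals of length $\kappa$, we get
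\[
\int Z(Z-1)\le4n\sum_{0<m<n}\gamma_r(m\al)+2n\sum_{|m-N|<n}\gamma_r(m\al)\le C\kappa^2 .
\]
Next, $\|u^{(n)}\|_2\le C$ by (V2). So \eqref{slow} gives
\[
\int|A|^2u^{(n)}=\int|A|^2\,\frac1{n'}\sum_{q=0}^{n'-1}u^{(n)}\circ R^q+O(\Lambda^{-1/4}).
\]
The average on the right equals $\frac1{n'}\sum_{m=0}^{n-1}u^{(n')}\circ R^m$. By (V2) with $K=\Lambda^{1/2}$, it is within $C\Lambda^{-1/4}$ of the constant $c_u\kappa$ in $L^2$. This proves \eqref{E}.

{\em Step 3: contraction.} Put $A'=A(\cdot+r\mathbf e)$. Since $p_{v+r\mathbf e}=g+p_v(\cdot+r\mathbf e)$, we have $A_i=\frac12(A+e(\theta g)A')$. The parallelogram law gives
\[
\|A_i\|_2^2=\|A\|_2^2-\tfrac14\delta^2,\qquad\text{where }\delta=\|e(-\theta g)A-A'\|_2 .
\]
Composing with $R^n$ and using \eqref{slow}, we find $\|e(-\theta g\circ R^n)A-A'\|_2\le\delta+C\Lambda^{-1/4}$. Therefore
\[
|1-e(\theta)|^2\int_E|A|^2\le\big\|\big(e(-\theta g\circ R^n)-e(-\theta g)\big)A\big\|_2^2\le8\delta^2+C\Lambda^{-1/2}.
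\]
Together with \eqref{E}, this gives \eqref{contr}. \qed

\subsection{Pairwise independent joinings}

\begin{lemma}\label{hit}
Let $b\le1$ and $K\ge4$ belong to $2^\Z$. For small $r$ there is a set $B_r\subset\T^d$ with $|B_r|\le C_b/K$ and the following property. If $x\notin B_r$, $|x'-x|\le br/20$ and $br\le|v|\le r$, then $\vp(x'+v+n\al)\ne\vp(x'+n\al)$ for some $n\in[\frac K{4r},\frac K{2r})$.
\end{lemma}

\begin{proof}
Put $q=K/(4r)$. Let $B_r$ be the set where $u_r^{(q)}\circ R^q$ vanishes for one of the markers attached to $b$. The bound on $|B_r|$ follows from (V2) and Chebyshev's inequality. The rest is Lemma \ref{mark}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{general}]
Consider a pairwise independent $k$-fold self-joining of the map or of the flow. By mixing, its ergodic components are pairwise independent, so we may assume that it is ergodic. Let $\rho$ be the corresponding measure on $X^k$. We apply Proposition \ref{crit} with $\lambda=1$ and $\nu=\rho(\,\cdot\,|Y)$.

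Under $\nu$, each $x_i$ and each pair $(x_i,x_{i'})$, $i\ne i'$, has density at most $C$. Thus $H_\nu(\cP_j)\ge2j-C$, which gives (a) when $j_2$ is much larger than $j_1$. For small $r$, (C1) fails with probability at most
\[
C\,\frac Kr\Big(\sum_{0<m\le\kappa/r}\gamma_r(m\al)+\frac\kappa r\,|U_r|^2\Big)\le CK\kappa .
\]
By Lemma \ref{hit}, (C2) fails with probability at most $CC_b/K$. Taking $K$ large and then $\kappa$ small gives (b). So one coordinate is independent of the others, and the joining is a product by induction on $k$.

Finally, consider off-diagonal measures whose time differences all tend to infinity. By mixing, every limit of them is a pairwise independent joining, hence the product measure. This is mixing of all orders.
\end{proof}

\section{Strictly convex domains}\label{s.convex}

In this section $\Omega$ is strictly convex and $\al\in\cD$. Fix $0<\eta<1/2$ such that
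\begin{equation}\label{dio}
\|n\al\|\ge cn^{-1/(1+\eta)}\qquad(n\ge1).
\end{equation}
We use the classical stationary phase bounds \cite[Ch.~VIII]{St}, valid for any smooth convex body of positive curvature and any smooth $\psi$:
\begin{equation}\label{sp}
|\widehat{\psi\omega}(k)|\le C_\psi(1+|k|)^{-(d-1)/2},\qquad|\widehat{\chi_\Omega}(k)|\le C(1+|k|)^{-(d+1)/2}.
\end{equation}
The difference body $D=\Omega-\Omega$ is also smooth and positively curved. Fix a Schwartz function $W\ge0$ on $\R^d$ with $W\ge1$ on the ball of radius $2$ and with $\widehat W$ supported in the unit ball. Let $W_1$ be such a function on $\R$.

\begin{lemma}\label{count}
For $Q\ge1$ and $s>0$, we have $\#\{k\in\Z^d:|k|\le Q,\ \|k\cdot\al\|\le s\}\le CQ^d(s+Q^{-1-\eta})$.
\end{lemma}

\begin{proof}
By increasing $s$, we may assume that $s\ge C_0Q^{-1-\eta}$ with $C_0$ large. By Poisson summation, the number in question is at most
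\[
\sum_{k\in\Z^d,\,l\in\Z}W\Big(\frac kQ\Big)W_1\Big(\frac{k\cdot\al+l}s\Big)=sQ^d\sum_{n\in\Z,\,p\in\Z^d}\widehat{W_1}(sn)\,\widehat W(Q(p-n\al)).
\]
A non-zero term has $|n|\le1/s$ and $|p-n\al|\le1/Q$. By \eqref{dio} this forces $n=0$ and $|p|\le1$.
\end{proof}

\begin{lemma}\label{geom}
If $d\ge3$, then $\gamma_r(z)\le Cr^2/\|z\|$. If $d=2$, then
\[
\gamma_r(z)\le Cr^2/\|z\|+Cr^2\big(r+\dist(z,\partial D+\Z^2)\big)^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may work in $\R^d$, since boundedly many lifts of $z$ contribute. Cut $\partial\Omega$ into finitely many small caps. It suffices to estimate the intersection of the $r$-neighbourhoods of $\Sigma_1$ and $\Sigma_2+z$, for two caps $\Sigma_1,\Sigma_2$. If their normals make an angle bounded away from $0$ and $\pi$, its measure is $O(r^2)$. Otherwise, if it is non-empty, choose orthonormal coordinates $(x',x_d)$ in which both surfaces extend to graphs $x_d=h_1(x')$ and $x_d=h_2(x')$ over a common ball $B$ of fixed radius. The measure is then at most
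\[
Cr\,\big|\{x'\in B:|h(x')|\le Cr\}\big|,\qquad\text{where } h=h_1-h_2 .
\]

Suppose that the outer normals are nearly equal. Then the caps are close to each other, $z$ is small, and $h(x')=h_1(x')-h_1(x'-z')-z_d$. If $|z|=O(r)$, the bound $Cr^2/|z|$ is trivial. Otherwise $|z'|\ge c|z|$, because $|h|\le Cr$ somewhere. The Hessian of $h_1$ is definite, so the derivative of $h$ in the direction of $z'$ has modulus at least $c|z|$. This gives the bound $Cr^2/|z|$.

Suppose that the outer normals are nearly opposite. Then $h$ has a uniformly definite Hessian and a critical point in $B$, with critical value $h_0$. At distance $t$ from this point, $|h-h_0|$ is comparable to $t^2$ and its radial derivative is comparable to $t$. Integration in polar coordinates gives
\[
|\{|h|\le Cr\}|\le Cr(r+|h_0|)^{(d-3)/2}.
\]
This is $O(r)$ for $d\ge3$. Translating $\Omega+z$ vertically by $h_0$ makes it externally tangent to $\Omega$. Hence $|h_0|\ge\dist(z,\partial D)$, which settles the case $d=2$.
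\end{proof}

\begin{lemma}\label{pair}
For all $z\in\T^d$, $n\ge1$ and $\delta>0$,
\[
\sum_{|m|\le n,\ \|z+m\al\|\ge\delta}\gamma_r(z+m\al)\le C\Big(r^2n+\frac{r^2}\delta+r^{3/2}n^{1/(2+2\eta)}\Big).
\]
In particular, the last term is $o(r)$ when $n=O(1/r)$.
\end{lemma}

\begin{proof}
By \eqref{dio}, at most $1+Cns^{1+\eta}$ of the points $z+m\al$ lie in a ball of radius $s$. Summing over dyadic $s\ge\delta$, we see that the terms $Cr^2/\|z+m\al\|$ of Lemma \ref{geom} contribute at most $Cr^2(n+1/\delta)$.

Now let $d=2$. Let $\mathcal N(s)$ be the number of $|m|\le n$ for which $z+m\al$ is within $s$ of $\partial D+\Z^2$. Form the function $u_s$ of \eqref{ur} for the body $D$, with $\psi=1$ and $w=W$. It is at least $c$ on this neighbourhood. Poisson summation, \eqref{urhat} and \eqref{sp} give
\[
\mathcal N(s)\le C\sum_mW_1\Big(\frac mn\Big)u_s(z+m\al)\le Cns\sum_{|k|\le1/s,\ \|k\cdot\al\|\le1/n}(1+|k|)^{-1/2}.
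\]
Put $s_0=n^{-1/(1+\eta)}$ and let $s_0\le s\le1$. For $Q\le1/s$, Lemma \ref{count} shows that at most $CQ^{1-\eta}$ of these $k$ have $|k|\le Q$. Hence $\mathcal N(s)\le Cns^{1/2+\eta}$. The remaining terms of Lemma \ref{geom} therefore contribute at most
\[
Cr^{3/2}\mathcal N(s_0)+Cr^2\sum_{s\in[s_0,1]\text{ dyadic}}s^{-1/2}\mathcal N(s)\le Cr^{3/2}n^{1/(2+2\eta)}+Cr^2n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
For (V1), apply Lemma \ref{pair} with $z=\lfloor A/r\rfloor\al$, $n=\lceil(B-A)/r\rceil+1$ and $\delta=c(r/B)^{1/(1+\eta)}$. By \eqref{dio} no term of (V1) is omitted, and $r^2/\delta=o(r)$.

For (V2), put $n=K/r$. Then
\[
\|u_r^{(n)}-c_uK\|_2^2\le\sum_{k\ne0}|\widehat{u_r}(k)|^2\min(n,\|k\cdot\al\|^{-1})^2 .
\]
By Lemma \ref{count} and a dyadic decomposition of the values of $\|k\cdot\al\|$,
\[
\sum_{|k|\le Q}\min(n,\|k\cdot\al\|^{-1})^2\le C(Q^dn+Q^{d-1-\eta}n^2).
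\]
By \eqref{urhat} and \eqref{sp}, the frequencies with $Q/2<|k|\le Q$ thus contribute at most a constant, depending on the marker, times $K\,rQ(1+rQ)^{-2}+K^2Q^{-\eta}$. The sum of these expressions over dyadic $Q>Q_0$ is $O(K+K^2Q_0^{-\eta})$. The frequencies $0<|k|\le Q_0$ contribute $O_{Q_0}(r^2)$. Let $r\to0$ and then $Q_0\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{msj}}\label{s.msj}

We now assume the hypotheses of Theorem \ref{msj}. The two coordinates of a joining need not be independent, so the argument of Section \ref{s.crit} no longer shows that most points are clean. We will apply Proposition \ref{crit} to a measure carried by one long orbit segment. Along such a segment, the difference of the base points changes only by relatively small multiples of $\al$. This is where we use $d=2$.

\begin{lemma}\label{three}
\begin{itemize}
\item[(i)] For almost every $x$, the number of $n\in[0,N]$ with $|f^{(n)}(x)-n\bar f|>N^{0.26}$ is $o(N)$.
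\item[(ii)] For large $N$ and all $x$, a square of side $s\ge N^{-0.49}$ contains at most $CNs^2$ of the points $x+n\al$, $0\le n\le N$.
\item[(iii)] If $z\notin\Z\al$, there are infinitely many $M$ such that $\|z+m\al\|\ge M^{-0.55}$ for all $|m|\le M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The numbers $k\cdot\al$, $|k|\le Q$, are $c_\eps Q^{-2-\eps}$-separated modulo $1$. With \eqref{sp} and $\eps=0.01$ this gives
\[
\|f^{(n)}-n\bar f\|_2^2\le C\sum_{Q\text{ dyadic}}Q^{-3}\min\big(Q^{4+2\eps},\,n^2+nQ^{2+\eps}\big)\le Cn^{0.51}.
\]
So the proportion of $n\le N$ with deviation larger than $(N/2)^{0.26}$ has mean $O(N^{-0.01})$. This is summable over dyadic $N$, and (i) follows.

(ii) Bound the number of points by $\sum_{n\in\Z,\,p\in\Z^2}W_1(n/N)W((x+n\al+p-x_0)/s)$, where $x_0$ is the centre of the square, and apply Poisson summation. Only the frequencies with $|k|\le1/s$ and $\|k\cdot\al\|\le1/N$ occur. Since $\al$ is of Roth type, this leaves $k=0$.

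(iii) The numbers $d_M=\min_{|m|\le M}\|z+m\al\|$ are positive and tend to $0$. So $d_{M+1}<d_M$ for infinitely many $M$. For such $M$ there is $0<q\le2M+1$ with $\|q\al\|\le2d_M$. Hence $d_M\ge cM^{-0.51}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{msj}]
By Theorem \ref{general}, it suffices to treat two-fold joinings. Indeed, in a $k$-fold ergodic joining we can then group the coordinates that are joined off-diagonally. Representatives of the groups are pairwise independent, hence independent.

Let $\rho$ be the measure on $X^2$ corresponding to an ergodic two-fold self-joining. If $y-x\in\Z\al$, then $(y,s')=T_t(x,s)$ for a unique $t$, and this $t$ is invariant under the diagonal flow. So either the joining is off-diagonal, or $y-x\notin\Z\al$ almost surely. We assume the latter and verify the hypotheses of Proposition \ref{crit} with $k=2$ and $\lambda=1/2$. Since the map or flow is mixing, this will show that the joining is the product measure.

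{\em Choice of $\nu$.} Let $Y$ and $\eps$ be given. Choose a point $\xi=((x,s),(y,s'))$ whose orbit visits $Y$ with frequency $\rho(Y)$, such that $z=y-x\notin\Z\al$ and Lemma \ref{three}(i) holds for $x$ and $y$. Take a large $M$ from Lemma \ref{three}(iii), and put $N=M^2$.

For $0\le t\le\bar fN/2$, the base points of $T_t\xi$ are $x+n\al$ and $y+n'\al$ for some $0\le n,n'\le N$. Let $\mathcal T$ be the set of these $t$ for which $T_t\xi\in Y$ and
\[
|f^{(n)}(x)-n\bar f|\le N^{0.26},\qquad|f^{(n')}(y)-n'\bar f|\le N^{0.26}.
\]
Then $|\mathcal T|\ge\bar fN/5$. Let $\nu$ be the distribution of $T_t\xi$ for $t$ uniform in $\mathcal T$. Both $f^{(n)}(x)$ and $f^{(n')}(y)$ equal $t+O(1)$. Hence, under $\nu$, the pair of base points has the form
\begin{equation}\label{form}
(x',\ x'+z+m\al),\qquad x'=x+n\al,\quad0\le n\le N,\quad|m|\le CN^{0.26},
\end{equation}
and each value of $n$ has probability at most $C/N$. Let $j_1=\lceil0.3\log N\rceil$. Let $j_2$ be the largest integer not exceeding $0.48\log N$ that is congruent to $j_1$ modulo $\ell$.

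{\em Condition (a).} By \eqref{form}, at most $C_\eps4^{j_1}N^{0.26}$ atoms of $\cP_{j_1}$ have positive measure. By Lemma \ref{three}(ii), each atom of $\cP_{j_2}$ has measure at most $C4^{-j_2}$. Since $j_2-j_1=0.18\log N+O(1)$, for large $N$ we get
\[
H_\nu(\cP_{j_2})-H_\nu(\cP_{j_1})\ge2(j_2-j_1)-0.26\log N-O_\eps(1)\ge\tfrac12(j_2-j_1).
\]

{\em Condition (b).} Let $r=2^{2-j}$ with $j_1\le j\le j_2$, so that $N^{-0.48}\le r\le4N^{-0.3}$. Let $B'$ be the set of $x''\in\T^2$ for which there are distinct pairs $(z_1,n_1)$, $(z_2,n_2)$ in $\{0,z\}\times[-3K/r,3K/r]$ with
\[
|n_1-n_2|\le2\kappa/r,\qquad x''+z_1+n_1\al\in U_{2r},\qquad x''+z_2+n_2\al\in U_{2r}.
\]
For $|q|\le2\kappa/r\le M$, the numbers $\|z+q\al\|$, and the numbers $\|q\al\|$ with $q\ne0$, are all at least $\delta=N^{-0.275}$. Since $r/\delta\to0$, Lemma \ref{pair} gives
\[
|B'|\le C\,\frac Kr\Big(\sum_{0<|q|\le2\kappa/r}\gamma_{2r}(q\al)+\sum_{|q|\le2\kappa/r}\gamma_{2r}(z+q\al)\Big)\le CK\kappa+o(1),
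\]
uniformly in $j$. Put $B=B'\cup B_r\cup(B_r-z)$, with $B_r$ from Lemma \ref{hit}.

For large $N$ we have $|m|\le\kappa/r$ in \eqref{form}. Suppose that some $x''\notin B$ lies within $br/20$ of $x'$. Then the pair \eqref{form} satisfies (C1) by the definition of $B'$, and it satisfies (C2) by Lemma \ref{hit}. Now cut $\T^2$ into equal squares of diameter between $br/40$ and $br/20$. If the pair \eqref{form} is not clean, the square containing $x'$ is contained in $B$. By Lemma \ref{three}(ii), this happens for at most $CN|B|$ values of $n$. Thus
\[
\nu(\text{not clean at scale }r)\le C|B|\le CC_b/K+CK\kappa+o(1).
\]
The constants do not depend on $Y$ or $\eps$. Taking $K$ large and then $\kappa$ small gives (b) and completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{ae}}\label{app}

We compute a variance in $\al$, as in the metric theory of pair correlations \cite{RS}. Since $\partial\Omega$ is of finite type, there is $0<\beta\le1$ such that $|\widehat{\psi\omega}(k)|\le C_\psi|k|^{-\beta}$ for all smooth $\psi$ \cite[Ch.~VIII, \S3.2]{St}.

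\begin{lemma}\label{var}
Let $(u_r)$ be of the form \eqref{ur}, and put $\Gamma_r(z)=\int u_r(x)u_r(x+z)\,dx-c_u^2r^2$. Let $B>0$, and let $|c_{m,r}|\le1$ be given numbers. Then, for almost every $\al$,
\[
X_r(\al):=\sum_{1\le m\le B/r}c_{m,r}\,\Gamma_r(m\al)=o(r).
\]
\end{lemma}

\begin{proof}
We have $X_r(\al)=\sum_m\sum_{k\ne0}c_{m,r}|\widehat{u_r}(k)|^2e(mk\cdot\al)$. Put $\eps=\beta/(4d)$. By the divisor bound, a non-zero $q\in\Z^d$ can be written as $mk$ in at most $C|q|^\eps$ ways. Parseval's identity and the Cauchy--Schwarz inequality give
\[
\|X_r\|_2^2\le C(B/r)^{1+\eps}\sum_{k\ne0}|k|^\eps|\widehat{u_r}(k)|^4 .
\]
By \eqref{urhat}, $|\widehat{u_r}(k)|\le Cr|k|^{-\beta}$. Also $\sum_k|\widehat{u_r}(k)|^2=\|u_r\|_2^2\le Cr$. Splitting the last sum at $|k|=Q=r^{-1/(2d)}$, we bound it by
\[
Cr^4Q^d+Cr^3Q^{-\beta}\le Cr^{3+2\eps}.
\]
Hence $\|X_r/r\|_2^2=O(r^\eps)$, which is summable over the scales $r=2^{-j}$.
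\end{proof}

For (V1), take $\psi=1$, and take $w$ large on the ball of radius $2$, so that $u_r\ge\chi_{U_r}$. Then $\gamma_r\le\Gamma_r+c_u^2r^2$. Lemma \ref{var} gives (V1) almost surely for all rational $A<B$, and hence for all $A<B$.

For (V2), let $(u_r)$ be a marker and let $n=K/r$. Then
\[
\|u_r^{(n)}-c_uK\|_2^2=n\Gamma_r(0)+2n\sum_{0<m<n}\Big(1-\frac mn\Big)\Gamma_r(m\al).
\]
The first term is at most $c_uK$. The second is almost surely $o(1)$, by Lemma \ref{var}. There are only countably many markers and values of $K$, so the proposition follows. \qed

\begin{thebibliography}{99}
\bibitem{AKY} I. Alevy, R. Kenyon, R. Yi, {\em A family of minimal and renormalizable rectangle exchange maps}, arXiv:1803.06369.
\bibitem{Ca} J. W. S. Cassels, {\em An Introduction to Diophantine Approximation}, Cambridge University Press, 1957.
\bibitem{CC} N. Chevallier, J.-P. Conze, {\em Ergodicity of cocycles over 2-dimensional rotations}, arXiv:2501.15905.
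\bibitem{dJRS} A. del Junco, M. Rahe, L. Swanson, {\em Chacon's automorphism has minimal self joinings}, J. Analyse Math. 37 (1980).
\bibitem{dJR} A. del Junco, D. Rudolph, {\em On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{DF1} D. Dolgopyat, B. Fayad, {\em Deviations of ergodic sums for toral translations I. Convex bodies}, Geom. Funct. Anal. 24 (2014).
\bibitem{DF2} D. Dolgopyat, B. Fayad, {\em Limit theorems for toral translations}, Proc. Sympos. Pure Math. 89 (2015); arXiv:2006.11748.
\bibitem{Fa} B. Fayad, {\em Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{FK} B. Fayad, A. Kanigowski, {\em Multiple mixing for a class of conservative surface flows}, Invent. Math. 203 (2016).
\bibitem{FL} K. Fr\c{a}czek, M. Lema\'nczyk, {\em Ratner's property and mixing for special flows over two-dimensional rotations}, arXiv:1002.2734.
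\bibitem{FLL} K. Fr\c{a}czek, M. Lema\'nczyk, E. Lesigne, {\em Mild mixing property for special flows under piecewise constant functions}, Discrete Contin. Dyn. Syst. 19 (2007).
\bibitem{FO} N. Friedman, D. Ornstein, {\em Ergodic transformations induce mixing transformations}, Adv. Math. 10 (1973).
\bibitem{Ka} A. Katok, {\em Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980).
\bibitem{Ko} A. V. Kochergin, {\em On the absence of mixing in special flows over the rotation of a circle and in flows on a two-dimensional torus}, Dokl. Akad. Nauk SSSR 205 (1972).
\bibitem{OA} OpenAI, {\em Rokhlin's multiple-mixing problem for one transformation}, preprint, September 2026, github.com/openai/math.
\bibitem{Ra} M. Ratner, {\em Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem{RS} Z. Rudnick, P. Sarnak, {\em The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998).
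\bibitem{RT} V. V. Ryzhikov, J.-P. Thouvenot, {\em Disjointness, divisibility, and quasi-simplicity of measure-preserving actions}, Funct. Anal. Appl. 40 (2006).
\bibitem{Sc} W. M. Schmidt, {\em Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970).
\bibitem{St} E. M. Stein, {\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
\bibitem{Ve} W. A. Veech, {\em The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).
\bibitem{Zh} Y. Zhai, {\em Special flow systems with the minimal self-joining property}, arXiv:2507.10962.
\end{thebibliography}

\end{document}
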